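\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{condition}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[thm]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HF}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\per}{\mathrm{per}}

\title{Derivation of the Fr\"ohlich Hamiltonian for an electron\\ in an anharmonic ionic crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An electron moves through a lattice of point ions, which vibrate quantum mechanically in anharmonic wells and interact with each other and with the electron by Coulomb forces. We prove that for a light electron and heavy ions, in the thermodynamic limit, this system is governed by Fr\"ohlich's original Hamiltonian with optical phonons, at arbitrary coupling and without ultraviolet cutoff. The convergence covers the low eigenvalues, the time evolution, the energy--momentum relation and the effective mass.
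\end{abstract}

\section{Introduction and main results}

\subsection{The optical polaron}

An electron in a polar crystal displaces the ions around it and has to carry this distortion along. The standard description of the effect is due to Fr\"ohlich \cite{Fro37,Fro54}. It treats the polarization as a free quantum field with a single frequency $\omega>0$, and leads to the Hamiltonian
\begin{equation}\label{HF}
\HF=-\frac12\Delta_r+U(r)+\omega\cN+\frac{1}{2\pi}\sqrt{\omega\Big(\frac1{\kappa_\infty}-\frac1{\kappa_0}\Big)}\int_{\R^3}\frac{dk}{|k|}\big(a_ke^{ikr}+a_k^\dagger e^{-ikr}\big)
\end{equation}
on $L^2(\R^3)\otimes\cF$. Here $r$ is the position of the electron, $U$ is an external potential, $\cF$ is the bosonic Fock space over $L^2(\R^3)$, and $\cN=\int a_k^\dagger a_k\,dk$. The medium enters only through $\omega$ and its static and high-frequency dielectric constants $\kappa_0$ and $\kappa_\infty$. The operator is defined by its quadratic form \cite{LY}, and its dimensionless coupling constant is $\alpha=(\kappa_\infty^{-1}-\kappa_0^{-1})/\sqrt{2\omega}$.

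Much is known about \eqref{HF}, see e.g.\ \cite{GL,LTh,Mo}, but its usual justification \cite{Fro54,BH} is formal. The closest rigorous result is that of Lewin and Rougerie \cite{LR}. They place a light particle in a reduced Hartree--Fock crystal with fixed nuclei and derive Pekar's functional, in which the polarization is classical and static. A quantized field was obtained by My\'sliwy and Seiringer \cite{MS} for a different medium, the mean-field Bose gas on the unit torus. They mention the crystal as the harder problem and leave it aside. Their result was followed by derivations of the dynamics \cite{LP}, of the Gross--Pitaevskii regime \cite{LT}, and of a joint limit of large density and volume \cite{LPS}. All of these concern the acoustic phonons of a Bose gas. To our knowledge, \eqref{HF} has not been derived from the many-body Hamiltonian of a crystal.

Here we give such a derivation. The guiding idea is taken from \cite{MS}. A particle that couples with strength $N^{-1/2}$ to $N$ degrees of freedom only sees a linear field, because the energy controls the number of excitations and hence, through operator inequalities, all nonlinear terms. In a crystal, $N$ is the number of ions inside the polaron. The new difficulty is that the medium is infinitely extended and its ground state is far from that of any quadratic Hamiltonian. We therefore count excitations above the true anharmonic ground state, and only in the finitely many modes that the electron can resolve.

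\subsection{The crystal with one extra electron}

We use Gaussian units in which $\hbar$, the lattice spacing and the elementary charge equal $1$. For $L\in\mathbb N$, the Coulomb potential on the torus $\R^3/L\Z^3$ is
\[
G(R)=\frac{4\pi}{L^3}\sum_{0\ne k\in(2\pi/L)\Z^3}\frac{e^{ikR}}{|k|^2}.
\]
The crystal has the caesium chloride structure. For every $x\in\Gamma=\Z^3/L\Z^3$ there is a mobile ion of charge $Z>0$ at $x+u_x$, with $|u_x|<\delta$, and a fixed ion of charge $-Z$ at $x+b$, with $b=(\frac12,\frac12,\frac12)$. The potential energy of the ions, and their interaction with an electron at $R$, are
\begin{align}
W(u)&=\sum_xw(u_x)+\frac{Z^2}2\sum_{x\ne x'}G(x+u_x-x'-u_{x'})-Z^2\sum_{x,x'}G(x+u_x-x'-b),\\
V(R,u)&=-Z\sum_x\big(G(R-x-u_x)-G(R-x-b)\big).
\end{align}
The well $w$ represents the short-range forces.

\begin{condition}[Assumptions on the potentials]\label{ass}\leavevmode
\begin{enumerate}
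\item $0<\delta\le\frac14$, and $w$ is a $C^3$ function on $\{|u|\le\delta\}$ that is invariant under the full symmetry group of the cube. Thus $\nabla^2w(0)$ is a multiple $\nu$ of the identity.
\item There is $\omega_*>0$ such that $\nabla^2W(u)\ge\omega_*^2$ for all large $L$ and all $u$.
\item $U\in L^{3/2}(\R^3)+C_0(\R^3)$ is real-valued.
\end{enumerate}
\end{condition}

The second condition is a stability requirement. By Lemma~\ref{hess} it holds whenever the harmonic phonon frequencies are bounded away from zero and $\delta$ is small enough. The third condition allows for $U=0$ and for Coulomb potentials.

The electron has mass $\eps$ and the mobile ions have mass $\eps^{-2}$. Nothing else is scaled, apart from the external potential, which is taken to be slowly varying:
\begin{equation}\label{H}
H=-\frac1{2\eps}\Delta_R+\eps U(\eps R)+V(R,u)+H_{\rm cr},\qquad H_{\rm cr}=-\frac{\eps^2}2\Delta_u+W(u).
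\end{equation}
We impose Dirichlet conditions at $|u_x|=\delta$, and identify the torus with a cube centered at the origin. The limit of a light electron is the one used in \cite{LR}. The ionic mass is chosen so that the phonon energy and the binding energy of the polaron are both of order $\eps$. The polaron then has size $\eps^{-1}$. Throughout the paper, limits are taken along an arbitrary sequence with
\begin{equation}\label{limit}
\eps\to0,\qquad \ell:=\eps L\to\infty .
\end{equation}
No upper bound on $L$ is imposed, so this includes taking $L\to\infty$ first.

\subsubsection{How the Fr\"ohlich Hamiltonian arises}

Let $E_{\rm cr}$ be the ground state energy of $H_{\rm cr}$. In the variables $r=\eps R$ and $y=u/\sqrt\eps$, the operator $\eps^{-1}(H_{\rm cr}-E_{\rm cr})$ becomes
\[
K=-\tfrac12\Delta_y+W_\eps(y)-\eps^{-1}E_{\rm cr},\qquad W_\eps(y)=\eps^{-1}W(\sqrt\eps y),
\]
on the convex set $\Omega=\{y:|y_x|<\delta/\sqrt\eps\text{ for all }x\}$. Its positive normalized ground state is denoted by $\Psi_0$. We shall study $\eps^{-1}(H-E_{\rm cr})-E_\per$, that is,
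\begin{equation}\label{Heps}
H_\eps=-\tfrac12\Delta_r+U(r)+K+\eps^{-1}V(r/\eps,\sqrt\eps y)-E_\per
\end{equation}
on $L^2(\R^3/\ell\Z^3)\otimes L^2(\Omega)$. The constant
\begin{equation}\label{Eper}
E_\per=-\frac{2Z^2}{\pi^4}\sum_{n\in\Z^3,\ n_1+n_2+n_3\text{ odd}}|n|^{-6}
\end{equation}
is the second-order energy shift caused by the periodic potential $V(R,0)$.

If $W$ is replaced by its quadratic part, the long transverse and longitudinal waves have frequencies $\omega_T$ and $\omega$ given by
\begin{equation}\label{omega}
\omega_T^2=\nu-\tfrac{4\pi}3Z^2,\qquad \omega^2=\nu+\tfrac{8\pi}3Z^2 .
\end{equation}
If $V$ is linearized as well, the electron couples to the ions through $Z\eps^{3/2}\sum_xy_x\cdot\nabla_r|r-\eps x|^{-1}$. This is a coupling of strength $N^{-1/2}$ with $N=\eps^{-3}$, and it involves only longitudinal waves. In the continuum limit one arrives at \eqref{HF} with
\begin{equation}\label{LST}
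\kappa_\infty=1,\qquad \kappa_0=\omega^2/\omega_T^2,
\end{equation}
which is the Lyddane--Sachs--Teller relation \cite{LST}. The prefactor of the integral in \eqref{HF} then equals $Z/\sqrt{\pi\omega}$. From now on, $\HF$ has the parameters \eqref{omega} and \eqref{LST}.

This argument is not a proof. The anharmonic terms that it drops contribute an energy of order $\eps$ per ion to $K$. This diverges when summed over the polaron, let alone over the crystal.

\subsection{Main results}

\subsubsection{Theorem 1: the low-lying spectrum}

We write $E_0(A)\le E_1(A)\le\dots$ for the min-max values of a semibounded operator $A$.

\begin{thm}\label{thm1}
Under Assumption~\ref{ass}, in the limit \eqref{limit} and for every $j\ge0$,
\begin{equation}
\min\{E_j(\HF),\,E_0(\HF)+\omega_*\}\le\liminf E_j(H_\eps)\le\limsup E_j(H_\eps)\le E_j(\HF).
\end{equation}
\end{thm}

\begin{rem}
In particular, $\inf\operatorname{spec}H=E_{\rm cr}+\eps\big(E_\per+E_0(\HF)\big)+o(\eps)$, although $E_{\rm cr}$ is extensive and not known explicitly. For excited states a threshold is to be expected, since the crystal also has transverse and short-wave phonons, which are absent from $\HF$. By Lemma~\ref{hess}, $\omega_*$ can be taken within $O(\delta)$ of the lowest harmonic frequency.
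\end{rem}

\begin{rem}
Replacing $(w,Z^2)$ by $(\lambda w,\lambda Z^2)$ preserves Assumption~\ref{ass} and $\kappa_0$, and multiplies $\omega$ by $\sqrt\lambda$. Hence every $\alpha>0$ occurs.
\end{rem}

\begin{rem}
The model keeps the anharmonicity and the full Coulomb interaction, but it is still an idealization. One sublattice is frozen, so there are no acoustic phonons. The ions stay in their cells, where $W$ is assumed to be convex. There are no core electrons, which is why $\kappa_\infty=1$. Removing these restrictions remains open, and we do not obtain a rate of convergence.
\end{rem}

\subsubsection{The phonon coordinates}\label{coord}

To compare states we need a map between the two Hilbert spaces. Let $\fh$ be the real space of curl-free fields in $L^2(\R^3;\R^3)$, and put $\hat h(k)=\int h(z)e^{-ikz}dz$. The map $h\mapsto(2\pi)^{-3/2}ik\cdot\hat h(k)/|k|$ identifies the complexification of $\fh$ with the one-phonon space. The commuting operators $\xi(h)=(2\omega)^{-1/2}(a(h)+a^\dagger(h))$ form a Gaussian process with covariance $(h,h')/2\omega$, and $\cF$ is its $L^2$ space. The interaction in \eqref{HF} is $\xi(F_r)$, where $F_r(z)=Z\nabla_r|r-z|^{-1}$.

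For $h\in\fh$ with $\hat h$ compactly supported, continuous away from $0$ and $O(|p|^{-1})$ at $0$, let
\begin{equation}\label{disc}
h^\eps_x=\eps^{3/2}\ell^{-3}\sum_{0\ne p\in(2\pi/\ell)\Z^3}\hat h(p)e^{i\eps px},\qquad x\in\Gamma .
\end{equation}
For small $\eps$, the scalar product $(h^\eps,h'^\eps)$ is a Riemann sum, and it converges to $(h,h')$. Let $\fh_0\subset\fh$ be the dense subspace on which $\hat h\in C_c^\infty(\R^3\setminus\{0\})$. Let $\cD$ be the space of vectors $\Phi=\varphi(r,\xi(h_1),\dots,\xi(h_n))$, where $n$ is arbitrary, $h_i\in\fh_0$, and $\varphi$ is smooth, compactly supported in $r$, and bounded together with its derivatives. With the notation $y(f)=\sum_xf_x\cdot y_x$, we set
\begin{equation}
J\Phi=\varphi\big(r,y(h_1^\eps),\dots,y(h_n^\eps)\big)\,\Psi_0(y).
\end{equation}
This defines a linear map, since $h\mapsto h^\eps$ is linear. Lemma~\ref{vac} shows that $\|J\Phi\|\to\|\Phi\|$.

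Following Kuwae and Shioya \cite{KS}, we write $\psi_\eps\to\Phi$ if $\limsup\|\psi_\eps-J\Phi'\|\le\|\Phi-\Phi'\|$ for all $\Phi'\in\cD$. We write $\psi_\eps\rightharpoonup\Phi$ if $\psi_\eps$ is bounded and $(J\Phi',\psi_\eps)\to(\Phi',\Phi)$ for all $\Phi'\in\cD$. These notions have the usual properties. Every vector is a strong limit, bounded sequences have weakly convergent subsequences, the norm is weakly lower semicontinuous, and the scalar product of a strongly and a weakly convergent sequence converges. For example, a bare electron injected into the ground state of the crystal converges to the same electron in the phonon vacuum.

\subsubsection{Theorem 2: dynamics and eigenvectors}

\begin{thm}\label{thm2}
Under Assumption~\ref{ass}, the following holds in the limit \eqref{limit}.
\begin{enumerate}
\item If $\psi_\eps\to\Phi$, then $g(H_\eps)\psi_\eps\to g(\HF)\Phi$ for every bounded continuous function $g$. In particular, for every $t\in\R$ the reduced density matrix of the electron in the state $e^{-itH_\eps}\psi_\eps$ converges in trace norm to the one in $e^{-it\HF}\Phi$.
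\item If $E_j(\HF)<\min\{E_{j+1}(\HF),E_0(\HF)+\omega_*\}$, then the span of the first $j+1$ eigenvectors of $H_\eps$ has an orthonormal basis that converges to an orthonormal basis of the corresponding space for $\HF$.
\end{enumerate}
\end{thm}

\subsubsection{Theorem 3: the polaron band and the effective mass}

Let $U=0$. Then $H_\eps$ commutes with the translations
\[
(T_a\psi)\big(r,(y_x)_x\big)=\psi\big(r+a,(y_{x-a/\eps})_x\big),\qquad a\in\eps\Z^3 .
\]
For $q\in\R^3$, let $\cE_\eps(q)$ be the lowest eigenvalue of $H_\eps$ on the $T$-invariant functions, after $-i\nabla_r$ has been replaced by $q-i\nabla_r$. For $q\in(2\pi/\ell)\Z^3$ this is the lowest energy at crystal momentum $q$. Similarly, $\HF$ is the direct integral of the operators
\[
\HF(q)=\tfrac12(q-P_f)^2+\omega\cN+\xi(F_0),\qquad P_f=\int k\,a_k^\dagger a_k\,dk .
\]
Put $\cE(q)=E_0(\HF(q))$. It is known that $\cE(0)=E_0(\HF)$ and that this is a simple eigenvalue of $\HF(0)$ \cite{GL,Mo}. The inverse effective mass of the polaron is $\nabla^2\cE(0)$.

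\begin{thm}\label{thm3}
Under Assumption~\ref{ass} with $U=0$, in the limit \eqref{limit} and for every $q\in\R^3$,
\begin{equation}\label{band}
\min\{\cE(q),\,\cE(0)+\omega_*\}\le\liminf\cE_\eps(q)\le\limsup\cE_\eps(q)\le\cE(q).
\end{equation}
Moreover, $\cE_\eps$ is analytic near $0$ for small $\eps$, and $\nabla^2\cE_\eps(0)\to\nabla^2\cE(0)$.
\end{thm}

\begin{rem}
Besides the strategy of \cite{MS}, the proofs use several known ideas. Convexity as a source of volume-independent semiclassical estimates goes back to \cite{BL,Sj,HS}, and bounding potentials by means of logarithmic Sobolev inequalities to \cite{Gr}. That macroscopic fluctuations of a quantum lattice system behave as free bosons is the theme of \cite{GVV}. The ultraviolet cutoff is introduced by the commutator method of \cite{LY}. Localizing the electron in order to retain finitely many modes is in the spirit of \cite{LTh}.
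\end{rem}

The letters $C$ and $c$ stand for positive constants that do not depend on $\eps$ and $L$. ``For small $\eps$'' means far enough along the sequence \eqref{limit}. Operator inequalities are meant in the sense of forms, $|x-x'|$ is the distance on the torus, and $\E$ is the expectation with respect to $\Psi_0^2\,dy$.

\section{Auxiliary estimates}

The four lemmas of this section concern the crystal without the electron. The first describes the Hessian of $W$, and uses only part 1 of Assumption~\ref{ass}.

\begin{lemma}\label{hess}
The matrix $D=\nabla^2W(0)$ is a Fourier multiplier, bounded uniformly in $L$. Its symbol satisfies $\hat D(0)=\omega_T^2$ and, for $0\neq k\in[-\pi,\pi]^3$,
\begin{equation}\label{Dk}
\hat D(k)=\omega_T^2+4\pi Z^2\,\frac{k\otimes k}{|k|^2}+O(|k|).
\end{equation}
Furthermore,
\begin{equation}\label{anh}
\big|\big((\nabla^2W(u)-D)f\big)_x\big|\le C\sum_{x'}\frac{(|u_x|+|u_{x'}|)(|f_x|+|f_{x'}|)}{(1+|x-x'|)^4}.
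\end{equation}
In particular, $\|\nabla^2W(u)-D\|\le C\delta$.
\end{lemma}

\begin{proof}
Away from its singularity, $\Delta G=4\pi L^{-3}$. By cubic symmetry the diagonal blocks of $D$ are multiples of the identity, and taking the trace shows that they equal $\nu-\frac{4\pi}3Z^2L^{-3}$. The other blocks are $-Z^2\nabla^2G(x-x')$.

Let $s$ be smooth and radial, supported in $|z|<\frac12$, with $\int s=1$. The entries of $\nabla^2G$ are harmonic away from $0$, so $\nabla^2(G*s)(x)=\nabla^2G(x)$ for $0\ne x\in\Gamma$. Moreover $\nabla^2(G*s)(0)=-\frac{4\pi}3(s(0)-L^{-3})$. Poisson summation therefore gives
\[
\hat D(k)=\nu-\frac{4\pi}3Z^2s(0)+4\pi Z^2\sum_{0\neq p\in k+2\pi\Z^3}\hat s(p)\frac{p\otimes p}{|p|^2}.
\]
The sum over $p\ne k$ is smooth in $k$. At $k=0$ it equals $\frac13(s(0)-1)$, by symmetry and Poisson summation. This proves the claims about $\hat D$.

By scaling, $|\nabla^3G(z)|\le C|z|^{-4}$ uniformly in $L$. Since $\delta\le\frac14$, the distance between two ions is at least half its equilibrium value. Applying the mean value theorem to each term of $\nabla^2W$ gives \eqref{anh}, and Young's inequality gives the norm bound.
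\end{proof}

The second lemma is the substitute for the a priori bound on the number of excitations in \cite{MS}. It rests on two classical results. First, by \cite[Theorem~6.1]{BL}, the Dirichlet ground state of $-\frac12\Delta+\frac12\omega_*^2|y|^2+(\text{convex function})$ on a convex domain is $e^{-\omega_*|y|^2/2}$ times a log-concave function. This applies to $\Psi_0$. Second, any probability density of the form $e^{-\omega_*|y|^2}\times(\text{log-concave function})$ satisfies
\begin{equation}\label{LSI}
\operatorname{Var}F\le\frac1{2\omega_*}\E|\nabla F|^2,\qquad
\E\,|F|^2\ln\frac{|F|^2}{\E|F|^2}\le\frac1{\omega_*}\E|\nabla F|^2,\qquad
\E\,e^{c(X-\E X)^2/\lambda^2}\le2
\end{equation}
for locally Lipschitz $F$ and real $X$ with $|\nabla X|\le\lambda$, where $c$ depends only on $\omega_*$; see \cite{BoL,Led}. The link to $K$ is the ground state representation
\begin{equation}\label{gsr}
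(F\Psi_0,KF\Psi_0)=\tfrac12\E|\nabla F|^2 .
\end{equation}
The function $\Psi_0$ is invariant under lattice translations and under $(y_x)\mapsto(-y_{-x})$. Hence
\begin{equation}\label{mean}
\E\,y_x=0,\qquad\E\,\nabla_{y_x}W_\eps=0 .
\end{equation}

\begin{lemma}\label{apriori}
If $X$ is a real function on $\Omega$ with $|\nabla X|\le\lambda$, then
\begin{equation}\label{X2}
(X-\E X)^2\le C\lambda^2(K+1),\qquad |X-\E X|\le C\lambda(K+1).
\end{equation}
Moreover, for small $\eps$ and all $x\in\Gamma$,
\begin{equation}\label{kin}
-\Delta_{y_x}\le C(K+1).
\end{equation}
\end{lemma}

\begin{proof}
If $\E|F|^2=1$, Jensen's inequality gives $\E|F|^2Y\le\E|F|^2\ln|F|^2+\ln\E e^Y$. Take $Y=c(X-\E X)^2/\lambda^2$ and use \eqref{LSI} and \eqref{gsr}. This is the first bound in \eqref{X2}, and it implies the second.

Let $\psi\in H^1_0(\Omega)$ be normalized, and fix a normalized $\phi\in C_c^\infty(\{|v|<1\})$. Trace out the ion $x$ from $\psi$ and reinsert it in the state $\phi$. The resulting mixed state has non-negative energy for $K$. If $y^v$ denotes $y$ with $y_x$ replaced by $v$, this says that
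\[
\tfrac12\|\nabla_{y_x}\psi\|^2\le(\psi,K\psi)+\tfrac12\|\nabla\phi\|^2+\iint|\psi(y)|^2|\phi(v)|^2\big(W_\eps(y^v)-W_\eps(y)\big)\,dy\,dv .
\]
The Hessian of $W_\eps$ is bounded by Lemma~\ref{hess}, so the last bracket is at most $C(1+|y_x|^2+|\nabla_{y_x}W_\eps|^2)$. The components of $y_x$ and $\nabla_{y_x}W_\eps$ have bounded gradients and mean zero, and \eqref{X2} completes the proof.
\end{proof}

The third lemma shows that $\Psi_0$ is asymptotically a vacuum for every long longitudinal wave. We write $\partial_f=\sum_xf_x\cdot\nabla_{y_x}$, and extend functions on $\Omega$ by zero.

\begin{lemma}\label{vac}
For every $h\in\fh_0$,
\begin{equation}\label{score}
\big\|\big(\partial_{h^\eps}+\omega\,y(h^\eps)\big)\Psi_0\big\|\to0 .
\end{equation}
Consequently, for $h_1,\dots,h_n\in\fh_0$ the joint law of the $y(h_i^\eps)$ converges weakly to that of the $\xi(h_i)$, and all its moments stay bounded.
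\end{lemma}

\begin{proof}
Let $f=h^\eps$. Then $\|f\|\le C$. By Poisson summation, $\eps^{-3/2}f$ samples the periodization of a Schwartz function, so $\sum_x|f_x|\le C\eps^{-3/2}$.

\emph{Step 1: the force is linear.} The function $X=\partial_fW_\eps-\omega^2y(f)$ has mean zero, and
\[
\nabla X=\big(\nabla^2W(\sqrt\eps y)-D\big)f+(D-\omega^2)f .
\]
The last term has norm $O(\eps)$ by \eqref{Dk}, because $\hat h(p)$ is parallel to $p$. Since $\E|u_x|^2=\eps\E|y_x|^2\le C\eps$, the bound \eqref{anh} and the inequalities of Minkowski and Young show that the first term has mean square norm $O(\eps)$. The variance bound in \eqref{LSI} gives
\begin{equation}\label{force}
\big\|\big(\partial_fW_\eps-\omega^2y(f)\big)\Psi_0\big\|\le C\sqrt\eps .
\end{equation}

\emph{Step 2: the walls are negligible.} Let $\theta$ be smooth, compactly supported in $|u|<\delta$, and equal to $1$ for $|u|\le\delta/2$. Let $\zeta$ be smooth, equal to $1$ for $|u|\ge\delta/2$ and to $0$ for $|u|\le\delta/4$. Put $\theta_x=\theta(\sqrt\eps y_x)$ and $\zeta_x=\zeta(\sqrt\eps y_x)$. By \eqref{LSI}, the event $\sqrt\eps|y_x|\ge\delta/4$ has probability at most $Ce^{-c/\eps}$, and $\nabla_{y_x}W_\eps$ has bounded fourth moment. Applying \eqref{kin} and \eqref{gsr} to $\zeta_x\Psi_0$, we obtain
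\begin{equation}\label{wall}
\|\zeta_x\nabla_{y_x}\Psi_0\|+\|\zeta_x(\nabla_{y_x}W_\eps)\Psi_0\|\le Ce^{-c/\eps}.
\end{equation}
As $\Omega$ is convex, $\Psi_0\in H^2(\Omega)$. If $\partial$ is a derivative in $y_x$, taking difference quotients shows that $\theta_x\partial\Psi_0\in H^1_0(\Omega)$. Differentiating $K\Psi_0=0$ yields
\[
K(\theta_x\partial\Psi_0)=-\theta_x(\partial W_\eps)\Psi_0-\operatorname{div}_{y_x}\big((\nabla\theta_x)\,\partial\Psi_0\big)+\tfrac12(\Delta\theta_x)\,\partial\Psi_0 .
\]
By \eqref{kin} and \eqref{wall}, the right side equals $-(\partial W_\eps)\Psi_0+O(e^{-c/\eps})$ in the norm $\|\cdot\|_{-1}=\|(K+1)^{-1/2}\cdot\|$. Now put $\Theta=\sum_x\theta_xf_x\cdot\nabla_{y_x}\Psi_0$. Summing over $x$, and using \eqref{wall}, \eqref{force} and the bound on $\sum_x|f_x|$, we get
\[
\|\Theta-\partial_f\Psi_0\|\to0,\qquad\|K\Theta+\omega^2y(f)\Psi_0\|_{-1}\to0 .
\]

\emph{Step 3.} We also have the identity $K\,y(f)\Psi_0=-\partial_f\Psi_0$. Therefore
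\[
(K+\omega)\big(\Theta+\omega y(f)\Psi_0\big)=\big(K\Theta+\omega^2y(f)\Psi_0\big)+\omega\big(\Theta-\partial_f\Psi_0\big)
\]
tends to zero in $\|\cdot\|_{-1}$. Since $K\ge0$, this proves \eqref{score}.

For the last assertion we may assume that the $h_i$ are orthonormal. Let $e_1,\dots,e_n$ be the Gram--Schmidt orthonormalization of $h_1^\eps,\dots,h_n^\eps$. The matrix of this change of basis tends to the identity. The coordinates $s_i=y(e_i)$, together with those in the orthogonal complement, give a factorization $L^2(\R^{3|\Gamma|})=L^2(\R^n)\otimes L^2(\R^{3|\Gamma|-n})$. On the first factor define
\begin{equation}\label{ladder}
a_i=(2\omega)^{-1/2}(\partial_{s_i}+\omega s_i),\qquad\cN_n=\sum_{i=1}^na_i^\dagger a_i ,
\end{equation}
and let $\gamma_n$ be the normalized Gaussian that spans the kernel of $\cN_n$. By \eqref{score}, $\|a_i\Psi_0\|\to0$. Hence there are unit vectors $\Xi$ in the second factor with
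\begin{equation}\label{prod}
\|\Psi_0-\gamma_n\otimes\Xi\|\to0 .
\end{equation}
This gives the convergence of the laws. The moments are bounded by \eqref{LSI}.
\end{proof}

We keep the notation of the last paragraph, and let $\Pi$ be the projection onto $L^2(\R^n)\otimes\Xi$. The fourth lemma says that an excitation of one of the $n$ selected modes costs the energy $\omega$, and that leaving the state $\Xi$ costs at least $\omega_*$ in addition.

\begin{lemma}\label{count}
For fixed orthonormal $h_1,\dots,h_n\in\fh_0$ and fixed $t>0$,
\begin{equation}
\min\{\omega\cN_n,t\}+\omega_*(1-\Pi)\le K+o(1)(K+1)
\end{equation}
as forms on $H^1_0(\Omega)$.
\end{lemma}

\begin{proof}
Call the left side $B_t$. Suppose first that $\psi=F\Psi_0$ with $|F|\le M$. Then
\[
\sqrt\omega\,a_i\psi=2^{-1/2}(\partial_{s_i}F)\Psi_0+\sqrt\omega\,Fa_i\Psi_0,
\]
and the last term has norm $M\,o(1)$. Let $\bar F$ be the conditional expectation of $F$ given $s$. The vector $\bar F\,\gamma_n\otimes\Xi$ lies in the range of $\Pi$, so by \eqref{prod}
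\[
\|(1-\Pi)\psi\|\le\|(F-\bar F)\Psi_0\|+M\,o(1).
\]
The conditional densities are again of the form to which \eqref{LSI} applies. Thus $\omega_*\E|F-\bar F|^2\le\frac12\E|\nabla_\perp F|^2$, where $\nabla_\perp$ is the gradient in the directions orthogonal to the $e_i$. With \eqref{gsr} we conclude that
\begin{equation}\label{bdd}
\|B_t^{1/2}\psi\|\le\|K^{1/2}\psi\|+M\,o(1).
\end{equation}

Now let $\psi=F\Psi_0\in C_c^\infty(\Omega)$ be normalized, and let $\psi_M=\min\{1,M/|F|\}\psi$ with $M\ge2$. By \eqref{gsr}, $\|K^{1/2}\psi_M\|\le\|K^{1/2}\psi\|$. By the entropy bound in \eqref{LSI},
\[
\|\psi-\psi_M\|^2\le\E\,|F|^2\,1_{|F|>M}\le\frac{C}{\ln M}(\psi,(K+1)\psi).
\]
We apply \eqref{bdd} to $\psi_M$ and use $B_t\le t+\omega_*$ for $\psi-\psi_M$. This gives
\[
\|B_t^{1/2}\psi\|\le\|K^{1/2}\psi\|+M\,o(1)+C\Big(\frac{t+\omega_*}{\ln M}\Big)^{1/2}\|(K+1)^{1/2}\psi\| ,
\]
where $o(1)$ depends neither on $\psi$ nor on $M$. It remains to let $M\to\infty$ slowly.
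\end{proof}

\section{Comparing $H_\eps$ and $\HF$}

Fix a smooth radial function $0\le\eta\le1$, supported in the unit ball and equal to $1$ near $0$. For $\Lambda\ge1$, let $F_r^\Lambda\in\fh$ be obtained by multiplying $\hat F_r(p)$ by $\eta(p/\Lambda)$, and let $\HF^\Lambda$ be \eqref{HF} with $F_r^\Lambda$ in place of $F_r$. Its microscopic counterpart is
\begin{equation}
H_\eps^\Lambda=-\tfrac12\Delta_r+U+K+y(f_r),\qquad f_r=(F_r^\Lambda)^\eps .
\end{equation}
Explicitly,
\[
(f_r)_x=Z\eps^{3/2}\nabla G_\Lambda(r-\eps x),\qquad G_\Lambda(r)=\frac{4\pi}{\ell^3}\sum_{0\ne p\in(2\pi/\ell)\Z^3}\eta(p/\Lambda)\frac{e^{ipr}}{|p|^2},
\]
and $\|f_r\|^2\le C\Lambda$ for small $\eps$. The operator $H_\eps^\Lambda$ still contains the full anharmonic crystal. Errors will be measured by $S=1-\Delta_r+K$.

\begin{proposition}\label{red}
There are $\eps\Z^3$-periodic functions $\beta(r)=1+O(\eps)$ with uniformly bounded gradients, and a constant $C$, such that for every $\Lambda\ge1$ and small $\eps$ (depending on $\Lambda$)
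\begin{equation}\label{red1}
\pm\big(\beta H_\eps\beta-H_\eps^\Lambda\big)\le C\Lambda^{-1/2}S .
\end{equation}
\end{proposition}

\begin{proof}
We split $G=G^<+G^>$ by means of the Fourier multiplier $\eta(k/\eps\Lambda)$. Accordingly $V=V_\per+V^>+V^<$, where $V_\per(R)=V(R,0)$ and
\[
V^{\gtrless}(R,u)=-Z\sum_x\big(G^\gtrless(R-x-u_x)-G^\gtrless(R-x)\big).
\]
For any bounded vector field $A(R,u)$, evaluated at $R=r/\eps$, integration by parts gives
\begin{equation}\label{ibp}
(\psi,\eps^{-1}(\operatorname{div}_RA)\psi)=-2\operatorname{Re}(A\psi,\nabla_r\psi).
\end{equation}

\emph{The periodic potential.} The function $V_\per$ is $\Z^3$-periodic with mean zero. Its singularities are of Coulomb type and $\Delta|R|=2/|R|$, so $A_\per=\nabla\Delta^{-1}V_\per$ is bounded. Let $\beta(r)=\exp\big(2\eps(\Delta^{-1}V_\per)(r/\eps)\big)$. Then $\nabla\beta=2A_\per\beta$, and completing the square in \eqref{ibp} gives
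\[
\big(\beta\psi,(-\tfrac12\Delta_r+\eps^{-1}V_\per)\beta\psi\big)=\tfrac12\|\beta\nabla\psi\|^2-2\|A_\per\beta\psi\|^2 .
\]
The Fourier coefficient of $V_\per$ at $2\pi n$ is $-8\pi Z|2\pi n|^{-2}$ if $n_1+n_2+n_3$ is odd, and zero otherwise. Hence the mean of $-2|A_\per|^2$ is $E_\per$. The bounded periodic function $2|A_\per|^2+E_\per$ is therefore the divergence of a bounded periodic field, and by \eqref{ibp} it is $O(\eps)S$ as a form. Thus
\[
\beta\big(-\tfrac12\Delta_r+\eps^{-1}V_\per-E_\per\big)\beta=-\tfrac12\Delta_r+O(\eps)S .
\]

\emph{Short waves.} We have $G^>=\operatorname{div}\mathsf a$, where $\mathsf a$ is the periodization of $\mathsf a_1(\eps\Lambda R)$ and $\hat{\mathsf a}_1(k)=-4\pi ik(1-\eta(k))|k|^{-4}$. The field $\mathsf a_1$ differs from $R/(2|R|)$ by a smooth function, and it decays rapidly at infinity together with its derivatives. For $\ell\ge1$ it follows that
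\begin{equation}\label{abound}
|\nabla^j\mathsf a(R)|\le C|R|^{-j}(1+\eps\Lambda|R|)^{-4},\qquad j=0,1,2 .
\end{equation}
Hence $V^>=\operatorname{div}_RA$ with $A=-Z\sum_x\big(\mathsf a(R-x-u_x)-\mathsf a(R-x)\big)$. Let $x_0$ be the lattice point closest to $R$, and write $A=A_0+A_1$, where $A_0$ is the term $x=x_0$.

For $x\ne x_0$ we have $|u_x|\le|R-x|/2$. We bound the $y$-gradient of $A_1$ by \eqref{abound} with $j=1$.For its mean we use Taylor's formula, \eqref{mean}, and \eqref{abound} with $j=2$. The result is
\[
|\nabla_yA_1|^2+|\E A_1|\le C\eps\sum_{x\ne x_0}|R-x|^{-2}(1+\eps\Lambda|R-x|)^{-4}\le\frac C\Lambda .
\]
By Lemma~\ref{apriori}, $|A_1|^2\le C\Lambda^{-1}(K+1)$ for every $R$. For the remaining term, \eqref{abound} gives
\[
|A_0|^2\le C\min\Big\{1,\frac{|u_{x_0}|}{|R-x_0|}\Big\}^2\le C\frac{|u_{x_0}|}{|R-x_0|}\le C\sqrt\eps\,\big(|y_{x_0}|^2+|R-x_0|^{-2}\big).
\]
By Lemma~\ref{apriori} and Hardy's inequality on each unit cube, this is at most $C\sqrt\eps\,S$. Inserting both bounds in \eqref{ibp}, we obtain $\pm\eps^{-1}V^>\le C(\Lambda^{-1/2}+\eps^{1/4})S$.

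\emph{Long waves.} In the rescaled variables,
\[
X:=\eps^{-1}V^<-y(f_r)=-Z\sum_x\big(G_\Lambda(r-\eps x-\eps u_x)-G_\Lambda(r-\eps x)+\eps u_x\cdot\nabla G_\Lambda(r-\eps x)\big).
\]
The mean $\E X$ is an $\eps\Z^3$-periodic function of $r$ with Fourier support in $0<|p|\le\Lambda$. It therefore vanishes when $\eps\Lambda<2\pi$. By Sobolev's inequality on cubes of side $2\eps$,
\[
|\nabla_yX|^2\le C\eps^5\sum_x\sup_{|v|\le\eps}|\nabla^2G_\Lambda(r-\eps x+v)|^2\le C\eps^2\|\nabla^2G_\Lambda\|^2_{H^2}\le C_\Lambda\eps^2 .
\]
Lemma~\ref{apriori} gives $|X|\le C_\Lambda\eps S$.

Finally, $\beta S\beta\le CS$. Since $|U|+|y(f_r)|\le C_\Lambda S$, conjugation by $\beta$ changes $U+K+y(f_r)$ only by $C_\Lambda\eps S$. Adding up the errors proves \eqref{red1}.
\end{proof}

We record the consequences that will be used. Let $\Lambda_0$ be large. For $\Lambda=\Lambda_0$, the terms $y(f_r)$ and $U$ are infinitesimally form bounded with respect to $S$, uniformly in $\eps$; for the former this follows from \eqref{X2}. Hence there are constants $c_0$ and $C$ with
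\begin{equation}\label{coerc}
C^{-1}S\le H_\eps+c_0\le CS .
\end{equation}
Combining this with \eqref{red1}, we get for all large $\Lambda$ and small $\eps$
\begin{equation}\label{sand}
(1-C\Lambda^{-1/2})(H_\eps^\Lambda+c_0)\le\beta(H_\eps+c_0)\beta\le(1+C\Lambda^{-1/2})(H_\eps^\Lambda+c_0).
\end{equation}
On the Fr\"ohlich side, $\xi(F_r-F_r^\Lambda)$ is the $r$-divergence of a field operator whose form factor has norm $O(\Lambda^{-1/2})$. Thus \cite{LY}
\begin{equation}\label{LYb}
\pm(\HF-\HF^\Lambda)\le C\Lambda^{-1/2}(1-\Delta_r+\cN)\le C\Lambda^{-1/2}(\HF+c_0),
\end{equation}
after increasing $c_0$ if necessary. For $U=0$ the same holds in each fiber. In both models, the cutoff therefore changes bounded min-max values, and the resolvent at $-c_0$ in norm, by $O(\Lambda^{-1/2})$.

By Sobolev's inequality, $U$ differs from a function in $C_c(\R^3)$ by an arbitrarily small multiple of $1-\Delta_r$, uniformly in $\ell\ge1$. For the same reason as above, it suffices to prove Theorem~\ref{thm1} and the first part of Theorem~\ref{thm2} for $U\in C_c(\R^3)$. We assume this from now on.

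Next, let $B\subset\R^3$ be a ball, and fix $\Lambda$ and $\sigma>0$. The maps $r\mapsto F_r^\Lambda$ and $r\mapsto f_r$ are Lipschitz, uniformly in $\eps$. Since $\fh_0$ is dense and \eqref{disc} is asymptotically isometric, there are orthonormal $h_1,\dots,h_n\in\fh_0$ such that, with $c_i(r)=(h_i,F_r^\Lambda)$,
\begin{equation}\label{modes}
\Big\|F_r^\Lambda-\sum_ic_i(r)h_i\Big\|+\Big\|f_r-\sum_ic_i(r)h_i^\eps\Big\|\le\sigma\qquad\text{for $r\in B$ and small $\eps$}.
\end{equation}

\begin{lemma}\label{core}
For $\Phi\in\cD$ and fixed $\Lambda$, we have $H_\eps^\Lambda J\Phi\to\HF^\Lambda\Phi$.
\end{lemma}

\begin{proof}
Let $\Phi=\varphi(r,\xi(h_1),\dots,\xi(h_n))$, and let $B$ contain its support in $r$. By enlarging the span of the $h_i$, we may assume that they are orthonormal and satisfy \eqref{modes}. A direct computation gives
\[
KJ\Phi=\Big(-\frac12\sum_{i,j}(h_i^\eps,h_j^\eps)\partial_i\partial_j\varphi+\omega\sum_iy(h_i^\eps)\partial_i\varphi\Big)\Psi_0-\sum_i\partial_i\varphi\,\big(\partial_{h_i^\eps}+\omega y(h_i^\eps)\big)\Psi_0 .
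\]
The last sum tends to zero by \eqref{score}. On functions of the $\xi_i=\xi(h_i)$, the operator $\omega\cN$ acts as $\sum_i(-\frac12\partial_i^2+\omega\xi_i\partial_i)$. So the first term converges to $\omega\cN\Phi$, by the second part of Lemma~\ref{vac}. In the same way,
\[
\Big(-\tfrac12\Delta_r+U+\sum_ic_i(r)y(h_i^\eps)\Big)J\Phi\to\Big(-\tfrac12\Delta_r+U+\sum_ic_i(r)\xi_i\Big)\Phi .
\]
By \eqref{modes} and \eqref{LSI}, the remaining parts of the two interactions contribute vectors of norm $O(\sigma)$, and $\sigma$ is arbitrary.
\end{proof}

\section{Proof of Theorem 1}

\subsection{Lower bound}

We begin with an electron confined to a fixed ball $B$. Let $H_{\eps,B}$ be the Dirichlet restriction of $H_\eps$ to $r\in B$. The second part of the following proposition will be needed for Theorem~\ref{thm3}.

\begin{proposition}\label{local}
For every $j\ge0$,
\begin{equation}\label{loc1}
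\liminf E_j(H_{\eps,B})\ge\min\{E_j(\HF),E_0(\HF)+\omega_*\}.
\end{equation}
If $\psi_\eps$ is supported in $r\in B$, with $\|\psi_\eps\|\to1$ and $\psi_\eps\rightharpoonup\Phi$, then
\begin{equation}\label{loc2}
\liminf(\psi_\eps,H_\eps\psi_\eps)\ge E_0(\HF)+\omega_*(1-\|\Phi\|^2).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\Lambda$ and $\sigma$, choose $h_1,\dots,h_n$ as in \eqref{modes}, and use the coordinates $s_i$ of \eqref{ladder}. On $L^2(B)\otimes L^2(\R^n)$, with Dirichlet conditions on $\partial B$, define for $0<t\le\infty$
\[
\mathsf h_t=-\tfrac12\Delta_r+U(r)+\sum_ic_i(r)s_i+\frac\sigma n|s|^2+\min\{\omega\cN_n,t\}.
\]
This operator does not depend on $\eps$. By \eqref{modes} and Lemma~\ref{apriori}, both $|y(f_r)-\sum_ic_is_i|$ and $\sigma|s|^2/n$ are at most $C\sigma(K+1)$, with $C$ independent of $n$. Lemma~\ref{count} and Proposition~\ref{red} then show that, for finite $t$ and small $\eps$,
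\begin{equation}\label{star}
\beta H_\eps\beta\ge\mathsf h_t+\omega_*(1-\Pi)-C(\sigma+\Lambda^{-1/2})S
\end{equation}
on functions supported in $B$. Here $\mathsf h_t$ and $\Pi$ act on different tensor factors.

We need three properties of $\mathsf h_t$. First, $\mathsf h_\infty-\sigma|s|^2/n$ is the compression of $\HF^\Lambda$ to states that are supported in $B$ and have phonons only in the modes $h_1,\dots,h_n$. Hence $E_j(\mathsf h_\infty)\ge E_j(\HF^\Lambda)$. Second,
\begin{equation}\label{tight}
\mathsf h_t\ge-\tfrac12\Delta_r+\min\{\omega\cN_n,t\}-C'
\end{equation}
with $C'$ independent of $t$, so the essential spectrum of $\mathsf h_t$ lies above $t-C'$. Third, $E_j(\mathsf h_t)\to E_j(\mathsf h_\infty)$ as $t\to\infty$. Indeed, by \eqref{tight}, unit vectors with bounded $\mathsf h_t$-energy are precompact as $t\to\infty$. Nearly optimal subspaces of dimension $j+1$ therefore converge along a subsequence. By lower semicontinuity and monotonicity in $t$, the $\mathsf h_\infty$-energy on the limiting subspace is at most $\lim_tE_j(\mathsf h_t)$.

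For both claims we need only consider states $\psi$ of bounded energy. By \eqref{coerc}, $S$ has bounded expectation in $\beta^{-1}\psi=\psi+O(\eps)$, so the last term in \eqref{star} is $O(\sigma+\Lambda^{-1/2})$. The $j$-th min-max value of $\mathsf h_t+\omega_*(1-\Pi)$ is at least $\min\{E_j(\mathsf h_t),E_0(\mathsf h_t)+\omega_*\}$. Letting $\eps\to0$, $t\to\infty$, $\sigma\to0$ and $\Lambda\to\infty$, in this order, gives \eqref{loc1}.

For large $t$, the spectral projection $P_t$ of $\mathsf h_t$ onto energies below $E_0(\mathsf h_t)+\omega_*$ has finite rank, and
\[
\mathsf h_t+\omega_*(1-\Pi)\ge E_0(\mathsf h_t)+\omega_*(1-P_t\Pi).
\]
If $\varphi\in C_c^\infty(B\times\R^n)$ and $\Phi'=\varphi(r,\xi(h_1),\dots,\xi(h_n))$, then \eqref{prod} shows that $(\varphi\gamma_n)\otimes\Xi=J\Phi'+o(1)$. The component of $\psi_\eps$ along $\Xi$ therefore converges weakly in $L^2(B\times\R^n)$ to a vector of norm at most $\|\Phi\|$. Hence $\limsup\|P_t\Pi\psi_\eps\|\le\|\Phi\|$, and \eqref{loc2} follows by taking the same limits.
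\end{proof}

To remove the confinement, fix a large $\varrho$. Choose a smooth partition $\sum_i\chi_i^2=1$ of the torus with $\sum_i|\nabla\chi_i|^2\le C\varrho^{-2}$, such that each $\chi_i$ is supported in a ball of radius $C\varrho$ centered at a point of $\eps\Z^3$. We arrange that the ball for $\chi_0$, called $B$, is centered at $0$, and that $\chi_i$ vanishes on the support of $U$ for $i\ne0$. A superscript $0$ will indicate that $U$ is set to zero. By the IMS formula and lattice translation invariance,
\[
(\psi,H_\eps\psi)\ge(\chi_0\psi,H_{\eps,B}\chi_0\psi)+E_0(H^0_{\eps,B})\sum_{i\ne0}\|\chi_i\psi\|^2-C\varrho^{-2}\|\psi\|^2 .
\]
Every space of dimension $j+1$ contains a $\psi\ne0$ for which $\chi_0\psi$ is orthogonal to the first $j$ eigenvectors of $H_{\eps,B}$. Hence
\[
E_j(H_\eps)\ge\min\{E_j(H_{\eps,B}),E_0(H_{\eps,B}^0)\}-C\varrho^{-2}.
\]
Moreover $E_0(\HF^0)\ge E_j(\HF)$. To see this, take $j+1$ translates of an almost minimizer of $\HF^0$ in $\cD$, whose supports in $r$ are disjoint from each other and from that of $U$. The lower bound in Theorem~\ref{thm1} now follows from \eqref{loc1}, applied with and without $U$, on letting $\varrho\to\infty$.

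\subsection{Upper bound}

The space $\cD$ is an operator core for $-\Delta_r+\cN$, and hence for $\HF^\Lambda$ by the Kato--Rellich theorem. Choose a subspace $Y\subset\cD$ of dimension $j+1$ on which $\HF^\Lambda\le E_j(\HF^\Lambda)+\sigma$. By Lemmas~\ref{vac} and~\ref{core}, the matrices of the scalar product and of $H_\eps^\Lambda$ on $JY$ converge to those of the scalar product and of $\HF^\Lambda$ on $Y$. Thus $\limsup E_j(H_\eps^\Lambda)\le E_j(\HF^\Lambda)$. We conclude by \eqref{sand} and \eqref{LYb}, letting $\Lambda\to\infty$. \qed

\section{Proof of Theorem 2}

\subsection{Functions of the Hamiltonian}

Let $\psi_\eps\to\Phi$. Given $\sigma>0$, choose $\Phi'\in\cD$ with $\|(\HF^\Lambda+c_0)\Phi'-\Phi\|\le\sigma$. By Lemma~\ref{core},
\[
\limsup\|(H_\eps^\Lambda+c_0)^{-1}\psi_\eps-J\Phi'\|\le C\limsup\|\psi_\eps-(H_\eps^\Lambda+c_0)J\Phi'\|\le C\sigma .
\]
Hence $(H_\eps^\Lambda+c_0)^{-1}\psi_\eps\to(\HF^\Lambda+c_0)^{-1}\Phi$. By \eqref{sand} and \eqref{LYb}, the same is true without the cutoff.

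The functions $g$ for which $\psi_\eps\to\Phi$ always implies $g(H_\eps)\psi_\eps\to g(\HF)\Phi$ form a uniformly closed algebra. By the Stone--Weierstrass theorem, it contains all continuous functions that vanish at infinity. If $g$ is merely bounded and continuous, write $g=g\chi+g(1-\chi)$ with a compactly supported cutoff $\chi$. The second part is negligible, since $\|(1-\chi(H_\eps))\psi_\eps\|\to\|(1-\chi(\HF))\Phi\|$, which can be made arbitrarily small.

It remains to check that strong convergence implies trace norm convergence of the electron density matrices. By approximation it suffices to treat $J\Phi$ with $\Phi\in\cD$. Its density matrix is the integral of the bounded continuous trace-class valued function $s\mapsto|\varphi(\cdot,s)\rangle\langle\varphi(\cdot,s)|$ against the law of the $y(h_i^\eps)$. This law converges by Lemma~\ref{vac}.

\subsection{Eigenvectors}

The operator $H_\eps$ has compact resolvent. Choose
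\[
E_j(\HF)<\lambda<\lambda'<\min\{E_{j+1}(\HF),E_0(\HF)+\omega_*\},
\]
and a continuous function $g$ that equals $1$ below $\lambda$ and $0$ above $\lambda'$. By Theorem~\ref{thm1}, for small $\eps$ the operator $g(H_\eps)$ is the projection onto the first $j+1$ eigenvectors of $H_\eps$. Take sequences that converge to orthonormal eigenvectors $\Phi_0,\dots,\Phi_j$ of $\HF$, and apply $g(H_\eps)$ to them. By the first part of the theorem, the resulting vectors still converge to the $\Phi_i$. Their Gram matrix tends to the identity, so orthonormalizing them gives the required basis. \qed

\section{Proof of Theorem 3}

Let $U=0$. Twisting adds $q\cdot(-i\nabla_r)+|q|^2/2$ to $H_\eps$. By \eqref{coerc}, the functions $\cE_\eps$ are therefore locally bounded and locally Lipschitz, uniformly in $\eps$. In \eqref{band} we may thus replace $\cE_\eps(q)$ by $\cE_\eps(q_\eps)$, where $(2\pi/\ell)\Z^3\ni q_\eps\to q$. This is the lowest eigenvalue of $H_\eps$ on the space
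\[
\mathcal H(q_\eps)=\{\psi:T_a\psi=e^{iq_\eps a}\psi\text{ for all }a\in\eps\Z^3\}.
\]
On the Fr\"ohlich side we set $T_a=e^{ia(-i\nabla_r+P_f)}$ for $a\in\R^3$. It replaces $r$ by $r+a$ and $\xi(h)$ by $\xi(h(\cdot+a))$. By \eqref{disc}, $T_aJ=JT_a$ for $a\in\eps\Z^3$.

\subsection{Upper bound}

Consider vectors $\phi=\varphi(\xi(h_1),\dots,\xi(h_n))\in\cF$, with $h_i\in\fh_0$ and $\varphi$ smooth and bounded with its derivatives. They are dense in the domain of $\cN^{1/2}$ and invariant under $e^{iaP_f}$, so they form a form core for $\HF^\Lambda(q)$. For such a $\phi$ put
\[
\psi(r,y)=e^{iq_\eps r}\,\varphi\big(y(h_1(\cdot-r)^\eps),\dots,y(h_n(\cdot-r)^\eps)\big)\Psi_0(y).
\]
Then $\psi$ and $\beta\psi$ belong to $\mathcal H(q_\eps)$. The following functions of $r$, in which norms and scalar products are those of $L^2(\Omega)$, are $\eps\Z^3$-periodic:
\[
\|\psi(r)\|^2,\qquad\|\nabla_r\psi(r)\|^2,\qquad(\psi(r),K\psi(r)),\qquad(\psi(r),y(f_r)\psi(r)).
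\]
We evaluate them for $r\in[0,\eps]^3$, using Lemma~\ref{vac}, \eqref{gsr} and \eqref{modes}. They converge uniformly to $\|\phi\|^2$, $\|(q-P_f)\phi\|^2$, $\omega(\phi,\cN\phi)$ and $(\phi,\xi(F_0^\Lambda)\phi)$, respectively. We use $\beta\psi$ as a trial state in \eqref{sand}, optimize over $\phi$, and let $\Lambda\to\infty$. By \eqref{LYb}, this proves the upper bound in \eqref{band}.

\subsection{Lower bound}

\begin{lemma}\label{fiber}
Let $E<\cE(0)+\omega_*$, and let $\psi_\eps\in\mathcal H(q_\eps)$ satisfy $\|\psi_\eps\|=\ell^{3/2}$ and $\|(H_\eps-E)\psi_\eps\|=o(\ell^{3/2})$. Then there is $\phi\in\cF$ such that, along a subsequence,
\[
\chi\psi_\eps\rightharpoonup\chi(r)\,e^{ir(q-P_f)}\phi\qquad\text{for all }\chi\in C_c^\infty(\R^3).
\]
Any such $\phi$ is non-zero and satisfies $\HF(q)\phi=E\phi$.
\end{lemma}

\begin{proof}
The densities in $r$ of $\psi_\eps$, $\nabla_r\psi_\eps$ and $(H_\eps-E)\psi_\eps$ are $\eps\Z^3$-periodic. Their means are $1$, $O(1)$ and $o(1)$, where we used \eqref{coerc} for the second. Commuting $\chi$ with the Laplacian, we therefore find
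\begin{equation}\label{quasi}
\|\chi\psi_\eps\|\to\|\chi\|_2,\qquad\limsup\|(H_\eps-E)\chi\psi_\eps\|\le C\big(\|\nabla\chi\|_2+\|\Delta\chi\|_2\big).
\end{equation}
A diagonal argument yields $\Phi\in L^2_{\rm loc}(\R^3;\cF)$ with $\chi\psi_\eps\rightharpoonup\chi\Phi$ for all $\chi$. If $\Phi'\in\cD$ and $\eps\Z^3\ni a_\eps\to a$, then $T_{a_\eps}J\Phi'=JT_{a_\eps}\Phi'\to T_a\Phi'$. Hence $T_a\Phi=e^{iqa}\Phi$ for all $a\in\R^3$, which means that $\Phi(r)=e^{ir(q-P_f)}\phi$ for some $\phi\in\cF$.

Take $\chi_\varrho(r)=\varrho^{-3/2}\chi_1(r/\varrho)$ with $\|\chi_1\|_2=1$ and $\varrho\ge1$. Then $\|\chi_\varrho\Phi\|=\|\phi\|$, and the last bound in \eqref{quasi} is $O(\varrho^{-1})$. From \eqref{loc2} we obtain
\[
E+C\varrho^{-1}\ge\cE(0)+\omega_*(1-\|\phi\|^2).
\]
Letting $\varrho\to\infty$ shows that $\phi\ne0$.

By Theorem~\ref{thm2} and self-adjointness, the resolvents also preserve weak convergence. So \eqref{quasi} implies that $\big((\HF+c_0)^{-1}-(E+c_0)^{-1}\big)\chi_\varrho\Phi$ has norm $O(\varrho^{-1})$. In the fiber decomposition this reads
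\[
\int|\hat\chi_\varrho(p)|^2\,\big\|\big((\HF(q+p)+c_0)^{-1}-(E+c_0)^{-1}\big)\phi\big\|^2\,\frac{dp}{(2\pi)^3}\le C\varrho^{-2}.
\]
The resolvent is norm continuous in $p$, and $(2\pi)^{-3}|\hat\chi_\varrho|^2$ is an approximate identity. As $\varrho\to\infty$ we get $\HF(q)\phi=E\phi$.
\end{proof}

Suppose that $\cE_\eps(q_\eps)\to E<\cE(0)+\omega_*$ along a subsequence. Lemma~\ref{fiber}, applied to the corresponding eigenvectors, shows that $E$ is an eigenvalue of $\HF(q)$. Thus $E\ge\cE(q)$, which completes the proof of \eqref{band}.

\subsection{The effective mass}

By \eqref{band}, $\cE_\eps(0)\to\cE(0)$. We claim that the second eigenvalue of $H_\eps$ on $\mathcal H(0)$, counted with multiplicity, stays a fixed distance above $\cE(0)$. Otherwise there are, along a subsequence, two orthogonal eigenvectors whose eigenvalues both tend to $\cE(0)$. Lemma~\ref{fiber} applies to each normalized linear combination of them, and the limit $\phi$ depends linearly on the coefficients. Since it never vanishes, $\cE(0)$ is a degenerate eigenvalue of $\HF(0)$, which is a contradiction.

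The perturbation $q\cdot(-i\nabla_r)+q\cdot q/2$ is form bounded relative to $H_\eps$, uniformly in $\eps$, by \eqref{coerc}. Together with the uniform gap, analytic perturbation theory \cite[Ch.~VII, \S4]{Kato} shows that $\cE_\eps$ extends to a uniformly bounded holomorphic function on a ball around $0\in\mathbb C^3$ that does not depend on $\eps$. By \eqref{band} and the continuity of $\cE$, these functions converge to $\cE$ on a real neighborhood of $0$. By Vitali's theorem, all their derivatives at $0$ converge as well. \qed

\end{document}
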